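\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{mainresult}{Theorem}
\renewcommand{\themainresult}{\Alph{mainresult}}
\theoremstyle{remark}
\newtheorem*{idea}{Idea of the proof}

\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sB}{\mathsf B}\newcommand{\sT}{\mathsf T}\newcommand{\sN}{\mathsf N}
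\newcommand{\gl}{\mathsf L}\newcommand{\gr}{\mathsf R}
\newcommand{\cO}{\mathcal O}\newcommand{\fg}{\mathfrak g}
\newcommand{\RY}{R_{\mathbf Y}}\newcommand{\UY}{U_{\mathbf Y}}
\newcommand{\red}{\mathrm{red}}\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\dlog}{dlog}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[Log Calabi--Yau compactifications from one cocycle]{Log Calabi--Yau
compactifications of relative character varieties from one cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14M35; Secondary 14E30, 14B05, 53D17}
\keywords{Relative character varieties, log Calabi--Yau compactifications,
Bruhat decomposition, logarithmic forms, symplectic singularities}

\begin{abstract}
Character varieties of surfaces are expected to be log Calabi--Yau. Su proved
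this for every connected complex reductive group and for conjugacy-class
closures with generic semisimple parts: each normalized component has a log
canonical compactification $(X,D)$ with $K_X+D\sim0$ and $X$ of Fano type. We
give a short algebraic proof, which needs no genericity and allows closed
surfaces. It also shows that every normalized component has symplectic
singularities.

The argument uses one group cocycle with values in two-forms. The Bruhat
decomposition shows that the Goldman form is logarithmic. A telescoping sum
shows that its inverse is quadratic in suitable generators of the coordinate
ring. The normalized projective closure in those generators is the required
compactification.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

\subsection{Relative character varieties}
Fix a connected complex reductive group $G$, integers $g,k\ge0$, and closures
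$Y_1,\dots,Y_k$ of conjugacy classes of $G$. Local systems on a surface of
genus $g$ with $k$ punctures, with local monodromies in the $Y_i$, are
described by the word
\begin{equation}\label{eq:word}
 \mu=\prod_{j=1}^g[A_j,B_j]\prod_{i=1}^kM_i,\qquad [A,B]=ABA^{-1}B^{-1},
\end{equation}
and the reduced affine schemes
\[
 \RY=\Bigl\{(A_j,B_j,M_i)\in G^{2g}\times\textstyle\prod_iY_i:\mu=1\Bigr\}_{\red},
 \qquad \UY=\RY\git G ,
\]
where $G$ acts by conjugation. The components of the normalization $\UY^\nu$
are the normalizations of the irreducible components of $\UY$.

\subsection{History and motivation}
A folklore conjecture asks for log Calabi--Yau compactifications of character
varieties; see \cite[Conj.~1.1]{AB}. Results for $\SL_2$ are due to Whang
\cite{Whang} and Arg\"uz--Bousseau \cite{AB}, and for $\SL_3$ to Kim
\cite{Kim}. Su treated all reductive groups when $k\ge1$ and the classes are
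compatible and intrinsically generic, a condition which rules out reducible
representations \cite[Thms.~A, 14.1]{Su}. His proof has three stages. The
singularities of the interior are analyzed through slices and nilpotent orbit
closures. A matrix-coefficient filtration and the Fock--Rosly bracket
\cite{FR} give a Poisson compactification. Finally, the poles of the volume
form are bounded by means of mixed Hodge theory, the parahoric Hitchin map and
nonabelian Hodge theory.

The closest work to ours is by Huang and Su
\cite[Lem.~3.3, Prop.~3.4]{HS}. They show that the Goldman form is logarithmic
and combine this with Su's filtration. The result is a log canonical
compactification, with canonical interior, of each normalized component on
which the form is generically nondegenerate. Their setting is generic
punctured data or a closed surface; twisted $\SL_n$- and $\GL_n$-character
varieties of every degree are treated in \cite[Thm.~1.2]{HS2}. Thus the plan
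of pairing a logarithmic form with a degree bound for its bracket is already
in \cite{Su,HS}. We claim no priority for the plan or for the logarithmic
property, and we have not compared our proof of that property with theirs.

That the Goldman form \cite{Goldman} comes from Milnor $K_2$ is known from
Fock--Goncharov \cite{FG} and Pappas \cite{Pappas}. Symplectic singularities
were established for closed surfaces in \cite{BS,HSS,Shu}, for punctured
surfaces and $\GL_n$ in \cite{ST,KS}, and for generic data in \cite[\S5]{Su}.

\subsection{Main results}
No condition is imposed on the classes in the following statements.

\begin{mainresult}[Section~\ref{sec:compact}]\label{thm:A}
Every irreducible component $U$ of $\UY^\nu$ is a dense open subset of a normal
projective variety $X$ such that, with $D=(X\setminus U)_\red$:
\begin{enumerate}
\item $D$ is the support of an effective ample Cartier divisor;
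\item $K_X+D\sim0$ integrally, and $(X,D)$ is log canonical;
\item $X$ is of Fano type, and hence is Cohen--Macaulay with rational
singularities;
\item the Goldman bracket extends to $X$, and the ideal of $D$ is Poisson.
\end{enumerate}
\end{mainresult}

For $k\ge1$ and compatible, intrinsically generic classes this is
\cite[Thm.~A]{Su}, with the refinements of \cite[Thm.~14.1]{Su}. We do not
address the other results of \cite{Su}, such as the normality criterion, the
toric degeneration, and the $\Q$-factoriality and connectedness of spectral
varieties. On the way to Theorem~\ref{thm:A} we prove the following.

\begin{mainresult}[Section~\ref{sec:interior}]\label{thm:B}
Every irreducible component $U$ of $\UY^\nu$ has symplectic singularities: its
smooth locus carries a symplectic form which extends regularly to every
resolution of $U$.
\end{mainresult}

\subsection{The model calculation}
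Take $G=\SL_2$ and $(g,k)=(1,1)$, and fix the trace $\tau$ at the puncture. In
the coordinates $x=\tr A$, $y=\tr B$, $z=\tr AB$, the variety and (up to a
constant) its Goldman form are
\[
 x^2+y^2+z^2-xyz=\tau+2,\qquad \omega=\frac{dx\wedge dy}{2z-xy}.
\]
On the double cover $x=\lambda+\lambda^{-1}$ the equation becomes
$(z-\lambda y)(z-\lambda^{-1}y)=\tau+2-x^2$, and
\[
 \omega=\dlog(z-\lambda y)\wedge\dlog\lambda .
\]
So $\omega$ has at most simple poles on every birational model. On the other
hand, the brackets of $x,y,z$ are, up to sign, the quadratic polynomials
$2z-xy$, $2x-yz$, $2y-zx$. This forces a pole along each line at infinity of
the cubic. For instance, along the line where $z$ stays finite,
$\omega=\frac{xy}{2z-xy}\dlog x\wedge\dlog y$, and the coefficient restricts
to $-1$.

\subsection{Ideas of the proofs}
\emph{The form.} The cocycle $\frac12\langle x^{-1}dx\wedge dy\,y^{-1}\rangle$
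defines a central extension of $G(K)$ by two-forms, for any field
$K\supset\C$. We define the Goldman form as the value of a lift of
\eqref{eq:word} to this extension. The cocycle is the usual one in the
finite-dimensional constructions of the form \cite{GHJW,AMM}; our notation is
that of Mellit \cite[\S3]{Mellit}, who also computes with it on Bruhat cells.
The extension splits modulo the forms $\dlog a\wedge\dlog a'$
(Lemma~\ref{lem:split}). The proof adapts Steinberg's argument that $K_2$ of a
field is generated by symbols; see \cite[\S9]{Milnor}.

\emph{Its inverse.} We write down the Hamiltonian vector field of an invariant
function (Proposition~\ref{prop:ham}). The resulting bracket has the shape
found by Fock and Rosly \cite{FR}, and the computation is a direct substitute
for the duality between quasi-Hamiltonian and quasi-Poisson structures
\cite{AKM}. It gives nondegeneracy and the degree bound together. The
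filtration in Corollary~\ref{cor:quadratic}, and the perturbation of the
boundary which gives Fano type, are Su's \cite[\S11]{Su}.

\emph{Where the argument is shorter.} The form is defined at every
field-valued point of $\RY$, and the Hamiltonian identity holds on a product of
copies of $G$, before the relation is imposed. We therefore never need the
tangent spaces, stabilizers, dimension or local structure of $\RY$. This
removes the first stage of \cite{Su} as well as the Hodge-theoretic one. It
also removes the cup-product description of the form and the nondegeneracy
hypothesis used in \cite[Prop.~3.4]{HS}, and it is the reason why genericity
plays no role.

\subsection{Organization and conventions}
Section~\ref{sec:background} states the classical facts that we use.
Sections~\ref{sec:form} and~\ref{sec:ham} construct the form and its inverse.
Sections~\ref{sec:interior} and~\ref{sec:compact} deduce Theorems~\ref{thm:B}
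and~\ref{thm:A}.

Throughout, $U_0$ is an irreducible component of $\UY$, with normalization $U$,
function field $F$ and dimension $d$. Both theorems are trivial for a point, so
we assume $d>0$. All fields contain $\C$, and $\Omega^p_K$ denotes K\"ahler
$p$-forms over $\C$. For a field extension $K\subset K'$ the map
$K'\otimes_K\Omega^p_K\to\Omega^p_{K'}$ is injective, and it is bijective if the
extension is algebraic.

\section{Background}\label{sec:background}

\subsection{Reductive groups and invariants}
Choose a maximal torus and a Borel subgroup $\sT\subset\sB\subset G$, and embed
$G$ in a special linear group so that $\sT$ is diagonal and $\sB$ is upper
triangular. Let $\sN\subset G(\C)$ be the normalizer of $\sT$. Fix a
nondegenerate invariant symmetric form $\langle\,,\rangle$ on $\fg=\Lie G$.

\begin{fact}[Structure theory {\cite[\S6.4, \S\S8.2--8.4]{Springer}}]
\label{fact:groups}
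Let $K$ be algebraically closed.
\begin{enumerate}
\item \textup{(Bruhat decomposition.)} $G(K)=\sB(K)\,\sN\,\sB(K)$.
\item For a simple root $\alpha$, let $x_\alpha(t)$ parametrize the root
subgroup and let $n_\alpha\in\sN$ represent the reflection. Each $b\in\sB(K)$
can be written $b=b_1x_\alpha(t)$ with $b_1$ and $n_\alpha b_1n_\alpha^{-1}$ in
$\sB(K)$. Each element of $\sN$ is a product of an element of $\sT(\C)$ and of
elements $n_\alpha$.
\item For a dominant cocharacter $\lambda$ of $\sT$, the elements $x$ for which
$\pi_\lambda(x)=\lim_{t\to0}\lambda(t)x\lambda(t)^{-1}$ exists form a parabolic
subgroup $Q_\lambda\supset\sB$. The map $\pi_\lambda$ is an endomorphism of
$Q_\lambda$ which sends $\sB$ into $\sB$. Every element of $Q_\lambda(K)$ is
conjugate in $Q_\lambda(K)$ to an element of $\sB(K)$. For $\lambda=0$ one has
$Q_\lambda=G$. For regular $\lambda$ one has $Q_\lambda=\sB$, and $\pi_\lambda$
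takes the diagonal part.
\end{enumerate}
\end{fact}

\begin{fact}[Affine quotients {\cite[Ch.~1, \S2]{MFK}}, {\cite[Thm.~1.4]{Kempf}}]
\label{fact:git}
Let $G$ act on an affine scheme $S$ of finite type over an algebraically closed
field of characteristic zero.
\begin{enumerate}
\item The invariant ring is finitely generated, and it surjects onto the
invariant ring of every closed $G$-stable subscheme. The map $S\to S\git G$ is
surjective and sends closed $G$-stable sets to closed sets. Its formation
commutes with field extension and with base change on $S\git G$.
\item \textup{(Hilbert--Mumford.)} Each fiber contains exactly one closed
orbit. For every point $s$ of the fiber there is a cocharacter $\lambda$ such
that $\lim_{t\to0}\lambda(t)s$ exists and lies in that orbit.
\end{enumerate}
\end{fact}

\begin{fact}[Commutative algebra]\label{fact:algebra}\mbox{}
\begin{enumerate}
\item If $\bigoplus_{p\ge0}I_p$ is a finitely generated graded algebra with
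$I_0=\C$, there is $e\ge1$ with $I_{ep}=(I_e)^p$ for all $p\ge1$
\cite[Ch.~III, \S1.3]{Bourbaki}.
\item A $\C$-derivation of a finitely generated $\C$-domain, extended to the
fraction field, preserves the normalization \cite[\S3]{Seidenberg}.
\end{enumerate}
\end{fact}

\subsection{Logarithmic forms and pairs}
Let $K$ be a finitely generated field of transcendence degree $r$ over $\C$. A
\emph{divisor of $K$} is a prime divisor $E$ on a normal variety with function
field $K$. Let $\cO_E$ be its local ring and $s$ a uniformizer. The module
\[
 \Omega^1(\log E)=\Omega^1_{\cO_E}+\cO_E\dlog s
\]
contains $\dlog a=da/a$ for every $a\in K^*$. A rational $p$-form is
\emph{regular} along $E$ if it lies in $\Omega^p_{\cO_E}$, and
\emph{logarithmic} along $E$ if it lies in $\bigwedge^p\Omega^1(\log E)$. For
$p=r$ the latter condition allows at most a simple pole.

\begin{lemma}\label{lem:log}
Let $E$ be a divisor of $K$.
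\begin{enumerate}
\item Suppose that $\ord_Et\ne0$, and that $z_2,\dots,z_r\in\cO_E$ have
algebraically independent restrictions to $E$. Then $\dlog t,dz_2,\dots,dz_r$
is a basis of $\Omega^1(\log E)$, and $s\dlog t,dz_2,\dots,dz_r$ is a basis of
$\Omega^1_{\cO_E}$.
\item Let $E'$ be a divisor of a finitely generated extension $K'\supset K$,
with $\cO_{E'}\cap K=\cO_E$. If $\eta\in\Omega^p_K$ is regular, respectively
logarithmic, along $E'$, then it is so along $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The functions $s,z_2,\dots,z_r$ are \'etale coordinates at a general point
of $E$. Writing $t=us^e$ with $u$ a unit gives
$\dlog t=(e+sc_1)\dlog s+\sum_{j\ge2}c_j\,dz_j$ with $c_j\in\cO_E$, and
$e+sc_1$ is a unit.

(ii) Expand $\eta$ in wedge products of the basis $\dlog t,dz_j$. By (i),
$\eta$ is logarithmic exactly when all coefficients have order $\ge0$. It is
regular exactly when, in addition, the terms containing $\dlog t$ have
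coefficients of order $>0$. By adjoining further functions $z_j$ we extend this
basis to one of the same kind for $E'$. The coefficients of $\eta$ do not
change, and their orders along $E$ and $E'$ have the same sign.
\end{proof}

Let $X$ be normal, let $K_X=\divi(\Omega)$ for a rational top form $\Omega$,
and let $\Delta\ge0$ be a $\Q$-divisor with $K_X+\Delta$ $\Q$-Cartier. The
discrepancy of a prime divisor $E$ on a normal birational model
$\pi:X'\to X$ is
\begin{equation}\label{eq:discrepancy}
 a(E;X,\Delta)=\ord_E\Omega-\ord_E\pi^*(K_X+\Delta).
\end{equation}
The pair is \emph{log canonical} if these numbers are all $\ge-1$, and
\emph{klt} if they are all $>-1$. A projective $X$ is of \emph{Fano type} if
some klt pair $(X,\Delta)$ has $-(K_X+\Delta)$ ample.

\begin{fact}[{\cite[Thms.~5.10, 5.22]{KM}}]\label{fact:klt}
If $(X,\Delta)$ is klt, then $X$ has rational singularities and is
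Cohen--Macaulay.
\end{fact}

\section{The Goldman form from a central extension}\label{sec:form}

The aim of this section is Corollary~\ref{cor:form}. It provides a rational
two-form on $U$ with two descriptions: an explicit formula, and an expression
in logarithmic differentials. Until that corollary, $K$ is an algebraically
closed field.

\subsection{The cocycle}
For $x,y\in G(K)$ put
\[
 (x|y)=\tfrac12\langle x^{-1}dx\wedge dy\,y^{-1}\rangle\in\Omega^2_K .
\]
Here $\langle\,\cdot\wedge\cdot\,\rangle$ pairs the $\fg$-components and wedges
the forms, so it is antisymmetric on $\fg\otimes\Omega^1_K$. In particular
$(x|x^{-1})=0$. By the Leibniz rule, $(x|y)+(xy|z)$ and $(x|yz)+(y|z)$ are both
equal to
\[
 (x|y)+(y|z)+\tfrac12\langle x^{-1}dx\wedge\Ad_y(dz\,z^{-1})\rangle .
\]
Hence the product
\[
 (x,\alpha)(y,\beta)=(xy,\ \alpha+\beta+(x|y))
\]
makes $\widehat G=G(K)\times\Omega^2_K$ a central extension of $G(K)$. We write
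$\hat x=(x,0)$; its inverse is $(x^{-1},0)$. Since the extension is central,
conjugation by $\hat x$ defines an action of $G(K)$ on $\widehat G$, and the
commutator of two elements of $\widehat G$ depends only on their images in
$G(K)$.

Let $\Lambda_K\subset\Omega^2_K$ be the $\C$-span of the forms
$\dlog a\wedge\dlog a'$ with $a,a'\in K^*$. We use three properties of the
cocycle.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item\label{C1} $(x|y)=0$ if $x$ or $y$ lies in $G(\C)$. The same holds if
$x,y\in G(K_0)$ for a subfield $K_0$ of transcendence degree at most one,
because $\Omega^2_{K_0}=0$.
\item\label{C2} $(x|y)=(\pi_\lambda x\,|\,\pi_\lambda y)$ for
$x,y\in Q_\lambda(K)$. Indeed, $\Lie Q_\lambda$ is the sum of the weight spaces
of $\lambda$ of weight $\ge0$. By invariance, the pairing on it factors through
the projection to weight zero, which is the differential of $\pi_\lambda$.
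\item\label{C3} For $b,b'\in\sB(K)$ the form $(b|b')$ lies in $\Lambda_K$, and
it vanishes if $b$ or $b'$ has its diagonal in $\sT(\C)$. This follows from
\ref{C2} for regular $\lambda$.
\end{enumerate}

\subsection{Two applications of the Bruhat decomposition}

\begin{lemma}[Splitting]\label{lem:split}
Let $\tilde x$ be the image of $\hat x$ in $\widehat G/\Lambda_K$. The
projection $\widehat G/\Lambda_K\to G(K)$ has a homomorphic section $\sigma$
with $\sigma(b)=\tilde b$ for all $b\in\sB(K)$.
\end{lemma}

\begin{idea}
Multiplying Bruhat cells reduces to a calculation with one parameter, and there
are no two-forms in one variable.
\end{idea}

\begin{proof}
Let $\Gamma$ be the set of products $\tilde b\,\tilde n\,\tilde b'$ with
$b,b'\in\sB(K)$ and $n\in\sN$. By \ref{C1} and \ref{C3}, the map
$x\mapsto\tilde x$ is multiplicative on $\sN$ and on $\sB(K)$. So $\Gamma$ is
stable under inversion, and under multiplication on either side by $\tilde b$
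for $b\in\sB(K)$. To see that $\Gamma$ is a group, it remains to prove
stability under left multiplication by each $\tilde n_\alpha$.

Write $b=b_1x_\alpha(t)$ as in Fact~\ref{fact:groups}(ii), and put
$c=n_\alpha b_1n_\alpha^{-1}\in\sB(K)$ and $y=n_\alpha x_\alpha(t)n$. By
\ref{C1} and \ref{C3},
\[
 \tilde n_\alpha\cdot\tilde b\,\tilde n\,\tilde b'=\tilde c\,\tilde y\,\tilde b'.
\]
The element $y$ lies in $G(K_0)$, where $K_0$ is the algebraic closure of
$\C(t)$ in $K$. By \ref{C1}, $x\mapsto\tilde x$ is multiplicative on $G(K_0)$.
The Bruhat decomposition of $G(K_0)$ therefore gives $\tilde y\in\Gamma$, as
required.

The group $\Gamma$ maps onto $G(K)$ by the Bruhat decomposition. If $bnb'=1$,
then $n\in\sB(K)$, so $\tilde b\,\tilde n\,\tilde b'=1$ by \ref{C3}. Thus
$\Gamma\to G(K)$ is an isomorphism, and $\sigma$ is its inverse.
\end{proof}

\begin{lemma}[Lifting a puncture]\label{lem:lift}
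Let $M\in G(K)$ have all its eigenvalues in $\C$, and write $M=hbh^{-1}$ with
$h\in G(K)$ and $b\in\sB(K)$. Then $M^\sharp=\hat h\,\hat b\,\hat h^{-1}$ does
not depend on the choice of $h$ and $b$.
\end{lemma}

\begin{proof}
Suppose also $M=h'b'h'^{-1}$, and write $h'^{-1}h=b_1nb_2$ with
$b_1,b_2\in\sB(K)$ and $n\in\sN$. Put $c=b_2bb_2^{-1}$ and
$c'=b_1^{-1}b'b_1$, so that $c'=ncn^{-1}$. The elements $b,c,c',b'$ lie in
$\sB(K)$ and are conjugate to $M$, so their diagonals lie in $\sT(\C)$. By
\ref{C3} and \ref{C1},
\[
 \hat b_2\,\hat b=\hat c\,\hat b_2,\qquad
 \hat n\,\hat c=\hat c'\,\hat n,\qquad
 \hat b_1\,\hat c'=\hat b'\,\hat b_1 .
\]
Hence the action of $h'^{-1}h$ carries $\hat b$ to $\hat b'$.
\end{proof}

\subsection{The lifted surface relation}
Let $\rho=(A_j,B_j,M_i)\in\RY(K)$. The characteristic polynomial is constant on
$Y_i$, so Lemma~\ref{lem:lift} applies to $M_i$. Define
$\omega(\rho)\in\Omega^2_K$ by
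\begin{equation}\label{eq:omega}
 \prod_j[\hat A_j,\hat B_j]\prod_iM_i^\sharp=(1,\omega(\rho)).
\end{equation}
This definition commutes with $\C$-embeddings of algebraically closed fields.

\begin{proposition}\label{prop:omega}
The form $\omega(\rho)$ lies in $\Lambda_K$, and it depends only on the image
of $\rho$ in $\UY(K)$.
\end{proposition}

\begin{proof}
For every $x$, the elements $\tilde x$ and $\sigma(x)$ differ by a central
factor, and they agree for $x\in\sB(K)$. So modulo $\Lambda_K$ the factors in
\eqref{eq:omega} are $\sigma([A_j,B_j])$ and $\sigma(M_i)$. Their product is
$\sigma(1)=1$, which proves the first assertion.

We have $(xMx^{-1})^\sharp=\hat xM^\sharp\hat x^{-1}$. Conjugating $\rho$
therefore conjugates the central element \eqref{eq:omega}, and leaves
$\omega(\rho)$ unchanged. By Fact~\ref{fact:git}(ii), after a conjugation there
is a dominant cocharacter $\lambda$ of $\sT$ such that the entries of $\rho$
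lie in $Q_\lambda(K)$ and $\pi_\lambda(\rho)$ lies in the closed orbit of the
fiber. By \ref{C2}, $(x,\alpha)\mapsto(\pi_\lambda x,\alpha)$ is an
endomorphism of the preimage of $Q_\lambda(K)$ in $\widehat G$. By
Fact~\ref{fact:groups}(iii) we may compute $M_i^\sharp$ with
$h\in Q_\lambda(K)$, so this endomorphism sends $M_i^\sharp$ to
$(\pi_\lambda M_i)^\sharp$. Applying it to \eqref{eq:omega} gives
$\omega(\pi_\lambda\rho)=\omega(\rho)$. The second assertion now follows from
the uniqueness of the closed orbit.
\end{proof}

To make \eqref{eq:omega} explicit, let $P=G^{2g+2k}$ have coordinates
$A_j,B_j,h_i,b_i$, and put $M_i=h_ib_ih_i^{-1}$. Then $\mu=y_1\cdots y_m$ is a
word in the $m=4g+3k$ letters
\begin{equation}\label{eq:letters}
 A_1,\ B_1,\ A_1^{-1},\ B_1^{-1},\ \dots,\ h_k,\ b_k,\ h_k^{-1}.
\end{equation}
With $w_0=1$ and $w_a=y_1\cdots y_a$, define a regular two-form on $P$ and a
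closed subvariety of $P$ by
\[
 \varpi=\sum_{a=1}^m(w_{a-1}|y_a),\qquad
 \widetilde R=\{\mu=1,\ b_i\in Y_i\cap\sB\text{ for all }i\}_\red .
\]
The map $\widetilde R\to\RY$ is surjective. At a $K$-point of $\widetilde R$
above $\rho$, the left side of \eqref{eq:omega} is $\hat y_1\cdots\hat y_m$.
Hence $\omega(\rho)$ is the pullback of $\varpi$ along that point.

\begin{corollary}\label{cor:form}
There is a form $\omega\in\Omega^2_F$ with the following properties.
\begin{enumerate}
\item Let $F\subset K$ be any field extension, and take a $K$-point of
$\widetilde R$ above the point $\Spec K\to\Spec F\to U_0$. The pullback of
$\varpi$ along this $K$-point is the image of $\omega$ in $\Omega^2_K$.
\item The form $\omega$ is closed, and it is logarithmic along every divisor of
$F$.
\end{enumerate}
\end{corollary}

\begin{proof}
Lift the generic point of $U_0$ to $\rho_0\in\RY(\overline F)$. The Galois
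conjugates of $\rho_0$ over $F$ have the same image in $\UY(\overline F)$. By
Proposition~\ref{prop:omega}, the element $\omega(\rho_0)$ of
$\overline F\otimes_F\Omega^2_F$ is Galois invariant. It is therefore a form
$\omega\in\Omega^2_F$. For (i), extend $F\subset K$ to
$\overline F\subset\overline K$ and apply the same proposition over
$\overline K$.

Since $\omega\in\Lambda_{\overline F}$, it is a $\C$-linear combination of
forms $\dlog a\wedge\dlog a'$ with all $a,a'$ in a finite extension $F'$ of
$F$. So it is closed, and logarithmic along every divisor of $F'$. Each divisor
of $F$ lies below a divisor of $F'$, as one sees by normalizing a model in
$F'$. Lemma~\ref{lem:log}(ii) gives (ii).
\end{proof}

When the $b_i$ are constant, $\varpi$ is the standard expression for the
Goldman form \cite{GHJW,AMM,Mellit}, up to a constant factor. We accordingly
call $\omega$ the Goldman form, but use only Corollary~\ref{cor:form}.

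\section{Hamiltonian vector fields}\label{sec:ham}

This section inverts $\omega$. Let $I=\C[G^{2g+k}]^G$ be the ring of invariant
functions of $A_j,B_j,M_i$. It surjects onto $\C[U_0]$, and we also regard its
elements as functions on $P$.

\subsection{A telescoping identity}
For a function $f$ of several $G$-valued variables, define the $\fg$-valued
\emph{gradients} in the variable $x$ by writing the partial differential as
\[
 d_xf=\langle\gl_xf,\,dx\,x^{-1}\rangle=\langle\gr_xf,\,x^{-1}dx\rangle .
\]
Thus $(\gl_xf)\,x=x\,(\gr_xf)$ as matrices. For $f\in I$ the gradients are
$G$-equivariant, and
\begin{equation}\label{eq:invariance}
 \sum_{x\in\{A_j,B_j,M_i\}}(\gl_xf-\gr_xf)=0 .
\end{equation}

\begin{proposition}\label{prop:ham}
For each $f\in I$ there is a regular vector field $\xi_f$ on $P$ such that:
\begin{enumerate}
\item $\xi_f(\mu)=0$ and $\xi_f(b_i)=0$ for all $i$;
\item $\iota_{\xi_f}\varpi=df$;
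\item for $f'\in I$, the function $\xi_f(f')$ is an integral linear combination
of the pairings $\langle\nabla f,\nabla'f'\rangle$, where $\nabla$ and
$\nabla'$ run through the gradients in the variables $A_j,B_j,M_i$. In
particular $\xi_f(f')\in I$.
\end{enumerate}
\end{proposition}

\begin{idea}
Insert an infinitesimal group element and its inverse between any two
consecutive letters of $\mu$. This does not change the product. The insertions
are chosen so that $x$ and $x^{-1}$ move consistently.
\end{idea}

\begin{proof}
Write $\gl_x,\gr_x$ for the gradients of $f$. At a puncture, the chain rule for
$M=hbh^{-1}$ gives
\begin{equation}\label{eq:chain}
 \gl_b=\Ad_h^{-1}\gl_M,\quad \gr_b=\Ad_h^{-1}\gr_M,\quad
 \gl_h=\gl_M-\gr_M,\quad \gr_h=\gl_b-\gr_b .
\end{equation}

\emph{Step 1: labels.} We define regular maps $q_0,\dots,q_m:P\to\fg$, with
$q_a$ placed just after the letter $y_a$. Start with $q_0=0$ and proceed block
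by block, numbering the labels of the current block from $0$. Its first label
is already known. The others are uniquely determined by
\[
\begin{array}{ll}
 q_0\,A\,q_1\,B\,q_2\,A^{-1}q_3\,B^{-1}q_4:&
 q_0-q_3=\gl_A,\quad q_2-q_3=\gr_B,\quad q_1-q_2=\gr_A,\quad q_1-q_4=\gl_B;\\[3pt]
 q_0\,h\,q_1\,b\,q_2\,h^{-1}q_3:&
 q_0-q_3=\gl_h,\quad q_1=\gl_b,\quad q_2=\gr_b .
\end{array}
\]
Across a handle the label decreases by $\gl_A-\gr_A+\gl_B-\gr_B$, and across a
puncture by $\gl_M-\gr_M$. So $q_m=0$ by \eqref{eq:invariance}. Let $x$ be one
of $A_j,B_j,h_i$. If $x$ stands between the labels $q,q'$, and $x^{-1}$ between
$q'',q'''$, then the definition and \eqref{eq:chain} give
\begin{equation}\label{eq:pair}
 q-q'''=\gl_x,\qquad q'-q''=\gr_x .
\end{equation}

\emph{Step 2: the vector field.} Define $\xi=\xi_f$ by
\begin{equation}\label{eq:xi}
 \xi(y_a)=y_aq_a-q_{a-1}y_a\qquad(1\le a\le m).
\end{equation}
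The prescriptions for $x$ and $x^{-1}$ agree. Indeed, $\xi(x)=xq'-qx$ implies
\[
 \xi(x^{-1})=x^{-1}q-q'x^{-1}=x^{-1}q'''-q''x^{-1},
\]
by \eqref{eq:pair} and $x^{-1}\gl_x=\gr_xx^{-1}$. At a puncture,
$\xi(b)=b\gr_b-\gl_bb=0$. The Leibniz rule and $q_0=0$ give
$\xi(w_a)=w_aq_a$, so $\xi(\mu)=\mu q_m=0$. This proves (i).

\emph{Step 3: the contraction.} Put $\theta_a=dw_a\,w_a^{-1}$. Then
\begin{equation}\label{eq:theta}
 \theta_a-\theta_{a-1}=\Ad_{w_{a-1}}(dy_a\,y_a^{-1})=\Ad_{w_a}(y_a^{-1}dy_a),
\end{equation}
and therefore $2\varpi=\sum_a\langle\theta_{a-1}\wedge\theta_a\rangle$. The
values $p_a=\theta_a(\xi)=\Ad_{w_a}q_a$ vanish for $a=0$ and $a=m$. Hence
\begin{align*}
 2\,\iota_\xi\varpi
 &=\sum_a\bigl(\langle p_{a-1},\theta_a\rangle-\langle p_a,\theta_{a-1}\rangle\bigr)
  =\sum_a\langle p_{a-1}+p_a,\ \theta_a-\theta_{a-1}\rangle\\
 &=\sum_a\bigl(\langle q_{a-1},dy_a\,y_a^{-1}\rangle+\langle q_a,y_a^{-1}dy_a\rangle\bigr).
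\end{align*}
The second equality adds the telescoping sum of the terms
$\langle p_a,\theta_a\rangle-\langle p_{a-1},\theta_{a-1}\rangle$, and the third
uses \eqref{eq:theta}. In the last sum a letter $b$ contributes $2d_bf$. By
\eqref{eq:pair}, a pair of letters $x,x^{-1}$ contributes
\[
 \langle q-q''',dx\,x^{-1}\rangle+\langle q'-q'',x^{-1}dx\rangle=2d_xf .
\]
This proves (ii).

\emph{Step 4: the bracket.} Use the numbering within a block. By \eqref{eq:xi},
a handle contributes to $\xi(f')$ the term
\[
 \langle q_1,\gr_Af'\rangle-\langle q_0,\gl_Af'\rangle
 +\langle q_2,\gr_Bf'\rangle-\langle q_1,\gl_Bf'\rangle .
\]
At a puncture $\xi(h)=(\gl_M-q_0)h$ and $\xi(b)=0$, so the contribution is
$\langle\gl_Mf-q_0,\ \gl_Mf'-\gr_Mf'\rangle$. Each label in these expressions
is an integral combination of gradients of $f$ in $A_j,B_j,M_i$. This proves
(iii).
\end{proof}

\subsection{Quadratic generators}
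For a linear subspace $W$ of a ring, $W^p$ is the span of the products of $p$
elements of $W$.

\begin{corollary}\label{cor:quadratic}\mbox{}
\begin{enumerate}
\item The form $\omega$ is nondegenerate over $F$; in particular $d=2n$ is
even. For $f\in F$ let $\xi_f$ be the derivation of $F$ with
$\iota_{\xi_f}\omega=df$. If $f\in\C[U_0]$, then $\xi_f$ preserves $\C[U_0]$.
\item Put $\{f,f'\}=\xi_f(f')$. The algebra $\C[U_0]$ is generated by a
finite-dimensional subspace $W$ with
\[
 1\in W,\qquad \{W,W\}\subset W^2 .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Since $\widetilde R\to\UY$ is surjective, some irreducible component $Z$ of
$\widetilde R$ maps dominantly to $U_0$. Let $f\in I$. The local flow of the
vector field $\xi_f$ on $P$ preserves $\mu$ and the $b_i$, so it preserves
$\widetilde R$. Near a general point of $Z$ we have $\widetilde R=Z$. Thus
$\xi_f$ is tangent to $Z$, and defines a derivation of $\C[Z]$. By
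Proposition~\ref{prop:ham}(iii), this derivation preserves the image of $I$,
which is the subring $\C[U_0]$.

Corollary~\ref{cor:form}(i), applied to $K=\C(Z)$, says that $\omega$ pulls
back to $\varpi|_Z$. So Proposition~\ref{prop:ham}(ii) gives
$\iota_{\xi_f}\omega=df$ in $\Omega^1_F$. These differentials span
$\Omega^1_F$ over $F$, so $\omega$ is nondegenerate. This proves (i), and shows
that the two uses of the symbol $\xi_f$ agree.

(ii) Let $V\subset\C[G^{2g+k}]$ be spanned by $1$ and the matrix entries of
$A_j,B_j,M_i$. The spaces $V^p$ increase and exhaust $\C[G^{2g+k}]$. They are
stable under left and right translation in each variable, so every gradient
maps $V^p$ into $\fg\otimes V^p$. Put $I_p=(V^p)^G$. By
Proposition~\ref{prop:ham}(iii), $\xi_f(f')\in I_{2p}$ for $f,f'\in I_p$.

The graded algebra $\bigoplus_pI_p$ is the invariant ring of the finitely
generated algebra $\bigoplus_pV^p$, so it is finitely generated. Choose $e$ as
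in Fact~\ref{fact:algebra}(i). Then $I_e$ generates $I$, and
$I_{2e}=(I_e)^2$. The image $W$ of $I_e$ in $\C[U_0]$ has the required
properties.
\end{proof}

Since $\omega$ is closed, $\{\,,\}$ is a Poisson bracket on $F$. This is the
Goldman bracket of Theorem~\ref{thm:A}.

\section{The interior}\label{sec:interior}

We now show that $\omega$ has no poles above $U$ and does not degenerate on the
smooth locus $U_{\mathrm{reg}}$.

\begin{proposition}\label{prop:regular}
Let $U'\to U$ be a birational morphism from a normal variety. Then $\omega$ is
regular along every prime divisor $E\subset U'$.
\end{proposition}

\begin{idea}
After an extension of discrete valuation rings, a point of the quotient lifts
to a representation with an invariant flag at each puncture. All the letters
\eqref{eq:letters} are then regular.
\end{idea}

\begin{proof}
After shrinking, assume that $U'$ is affine and that $E$ is the zero set of a
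function $t$. Put $S=\RY\times_{\UY}U'$, so that $S\git G=U'$ by
Fact~\ref{fact:git}(i). The closed subset
\[
 S'=\{(s,h_1\sB,\dots,h_k\sB):h_i^{-1}M_i(s)h_i\in\sB\text{ for all }i\}
 \subset S\times(G/\sB)^k
\]
maps properly, surjectively and $G$-equivariantly to $S$. Choose an irreducible
component of $S'$ which dominates $U'$. It is $G$-stable because $G$ is
connected. By Fact~\ref{fact:git}(i) its image in $U'$ is closed, and hence is
all of $U'$. Let $Z'$ be the normalization of this component. The zero set of
$t$ on $Z'$ has pure codimension one and maps onto $E$, so one of its
components $E'$ dominates $E$.

The matrices $A_j,B_j,M_i$ lie in $G(\cO_{E'})$. The bundle $G\to G/\sB$ is
Zariski locally trivial, so the flags lift to elements $h_i\in G(\cO_{E'})$.
With $b_i=h_i^{-1}M_ih_i$ we obtain an $\cO_{E'}$-point of $P$, whose generic
point lies in $\widetilde R$ above the generic point of $U_0$. The form
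$\varpi$ is regular on $P$. By Corollary~\ref{cor:form}(i), $\omega$ is
regular along $E'$, and by Lemma~\ref{lem:log}(ii) it is regular along $E$.
\end{proof}

The parity argument below is a variant of Kaledin's proof that Poisson brackets
extend to normalizations \cite{Kaledin}.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Proposition~\ref{prop:regular}, the closed form $\omega$ is regular on
$U_{\mathrm{reg}}$ and on every resolution of $U$. Its degeneracy locus in
$U_{\mathrm{reg}}$ is the zero divisor of $\omega^n$. It therefore suffices to
prove nondegeneracy at a general point $u$ of each prime divisor $E\subset U$.

The map $U\to U_0$ is finite, so there are $f_2,\dots,f_d\in\C[U_0]$ with
algebraically independent restrictions to $E$. Their differentials are linearly
independent at $u$. The vector fields $\xi_{f_j}$ are regular on $U$, by
Corollary~\ref{cor:quadratic}(i) and Fact~\ref{fact:algebra}(ii). The
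identities $\iota_{\xi_{f_j}}\omega=df_j$ now show that $\omega$ has rank at
least $d-1$ at $u$. Both the rank and $d$ are even, so the rank is $d$.
\end{proof}

\section{The compactification}\label{sec:compact}

Choose a basis $1,v_1,\dots,v_N$ of the space $W$ of
Corollary~\ref{cor:quadratic}. It defines a closed embedding
$U_0\subset\A^N$. Let $X$ be the normalization of the closure of $U_0$ in
$\PP^N$, and let $H$ be the pullback to $X$ of the hyperplane at infinity. The
map $X\to\PP^N$ is finite, so $X$ is projective and $H$ is an effective ample
Cartier divisor. The complement of its support $D$ is $U$. This is
Theorem~\ref{thm:A}(i).

\begin{proposition}\label{prop:boundary}
Let $E$ be a component of $D$, and let $\mathcal T_E$ be the $\cO_E$-module of
rational vector fields dual to $\Omega^1(\log E)$. Contraction with $\omega$ is
an isomorphism $\mathcal T_E\to\Omega^1(\log E)$. In particular
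$\ord_E\omega^n=-1$.
\end{proposition}

\begin{proof}
Contraction maps $\mathcal T_E$ into $\Omega^1(\log E)$ by
Corollary~\ref{cor:form}(ii). Both modules are free of rank $d$, so we only
need surjectivity.

Let $f_1$ be an element of the basis $1,v_1,\dots,v_N$ of smallest order along
$E$. This order is negative, because $E$ maps into the hyperplane at infinity.
The quotients of the basis elements by $f_1$ are regular along $E$, and are the
coordinates of an affine chart of $\PP^N$. The image of $E$ has dimension
$d-1$. So there are basis elements $f_2,\dots,f_d$ such that the functions
$f_j/f_1$ have algebraically independent restrictions to $E$. These functions
are in particular units of $\cO_E$. By Lemma~\ref{lem:log}(i),
\[
 \dlog f_1,\ \dots,\ \dlog f_d
\]
is a basis of $\Omega^1(\log E)$.

Every element of $W^2$ has order at least $2\ord_Ef_1=\ord_E(f_if_j)$. Hence
\[
 (\dlog f_j)\bigl(f_i^{-1}\xi_{f_i}\bigr)=\frac{\{f_i,f_j\}}{f_if_j}\in\cO_E
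 \qquad(1\le i,j\le d).
\]
Thus $f_i^{-1}\xi_{f_i}$ lies in $\mathcal T_E$. Its contraction with $\omega$
is $\dlog f_i$, which proves surjectivity. The Pfaffian of $\omega$ in the
basis above is therefore a unit, so $\omega^n$ generates
$\bigwedge^d\Omega^1(\log E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Part (i) was proved above. Put $\Omega=\omega^n$ and $K_X=\divi(\Omega)$.

\emph{The log Calabi--Yau property.} The form $\Omega$ has no zero or pole on
$U_{\mathrm{reg}}$ by Section~\ref{sec:interior}. It has a simple pole along
each component of $D$ by Proposition~\ref{prop:boundary}. So $K_X+D=0$ as a
Weil divisor. For every prime divisor $E$ over $X$, formula
\eqref{eq:discrepancy} and Corollary~\ref{cor:form}(ii) give
\[
 a(E;X,D)=\ord_E\Omega\ge-1 .
\]
This proves (ii).

\emph{Fano type.} Choose a rational $\epsilon>0$ such that
$\Delta=D-\epsilon H$ is effective. Then $-(K_X+\Delta)=\epsilon H$ is ample,
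and
\[
 a(E;X,\Delta)=\ord_E\Omega+\epsilon\ord_EH .
\]
If the center of $E$ lies in $D$, then $\ord_EH>0$, and this number is greater
than $-1$. Otherwise the center meets $U$, and the number is nonnegative by
Proposition~\ref{prop:regular}. So $(X,\Delta)$ is klt, and
Fact~\ref{fact:klt} completes the proof of (iii).

\emph{The bracket.} Let $f,f'$ be regular functions on an open subset of $X$.
Their bracket is regular at the points of $U_{\mathrm{reg}}$, where $\omega$ is
symplectic. Let $E$ be a component of $D$ meeting the open subset. By
Proposition~\ref{prop:boundary}, $\xi_f\in\mathcal T_E$. Since
$\dlog f'\in\Omega^1(\log E)$ for $f'\ne0$, we get $\{f,f'\}\in f'\cO_E$. Thus
$\{f,f'\}$ is regular in codimension one, and hence regular because $X$ is
normal. It vanishes on $D$ whenever $f'$ does. This proves (iv).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} A.~Alekseev, Y.~Kosmann-Schwarzbach and E.~Meinrenken,
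\emph{Quasi-Poisson manifolds}, Canad. J. Math. \textbf{54} (2002), 3--29.

\bibitem{AMM} A.~Alekseev, A.~Malkin and E.~Meinrenken, \emph{Lie group valued
moment maps}, J. Differential Geom. \textbf{48} (1998), 445--495.

\bibitem{AB} H.~Arg\"uz and P.~Bousseau, \emph{Log Calabi--Yau
compactifications of $SL(2,\C)$ character varieties}, arXiv:2608.10918.

\bibitem{BS} G.~Bellamy and T.~Schedler, \emph{Symplectic resolutions of
character varieties}, arXiv:1909.12545.

\bibitem{Bourbaki} N.~Bourbaki, \emph{Commutative algebra, Chapters 1--7},
Springer, 1989.

\bibitem{FG} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and
higher Teichm\"uller theory}, Publ. Math. IH\'ES \textbf{103} (2006), 1--211.

\bibitem{FR} V.~Fock and A.~Rosly, \emph{Poisson structure on moduli of flat
connections on Riemann surfaces and the $r$-matrix}, Amer. Math. Soc. Transl.
Ser.~2 \textbf{191} (1999), 67--86.

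\bibitem{Goldman} W.~Goldman, \emph{The symplectic nature of fundamental groups
of surfaces}, Adv. Math. \textbf{54} (1984), 200--225.

\bibitem{GHJW} K.~Guruprasad, J.~Huebschmann, L.~Jeffrey and A.~Weinstein,
\emph{Group systems, groupoids, and moduli spaces of parabolic bundles}, Duke
Math. J. \textbf{89} (1997), 377--412.

\bibitem{HSS} H.-C.~Herbig, G.~Schwarz and C.~Seaton, \emph{When does the zero
fiber of the moment map have rational singularities?}, arXiv:2108.07306.

\bibitem{HS} P.~Huang and T.~Su, \emph{The geometric $P=W$ conjecture for
reductive groups}, arXiv:2612.20976.

\bibitem{HS2} P.~Huang and T.~Su, \emph{Trace coordinates at infinity and the
geometric $P=W$ conjecture}, arXiv:2612.26816.

\bibitem{Kaledin} D.~Kaledin, \emph{Normalization of a Poisson algebra is
Poisson}, Proc. Steklov Inst. Math. \textbf{264} (2009), 70--73.

\bibitem{KS} D.~Kaplan and T.~Schedler, \emph{Multiplicative preprojective
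algebras are $2$-Calabi--Yau}, Algebra Number Theory \textbf{17} (2023),
831--883.

\bibitem{Kempf} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math.
\textbf{108} (1978), 299--316.

\bibitem{Kim} S.~Y.~Kim, \emph{Compactification of $\SL(3,\C)$-character
varieties of surfaces via skein algebras}, arXiv:2608.30217.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic
varieties}, Cambridge University Press, 1998.

\bibitem{Mellit} A.~Mellit, \emph{Cell decompositions of character varieties},
arXiv:1905.10685.

\bibitem{Milnor} J.~Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of
Math. Studies 72, Princeton University Press, 1971.

\bibitem{MFK} D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant
theory}, 3rd ed., Springer, 1994.

\bibitem{Pappas} G.~Pappas, \emph{Volume and symplectic structure for
$\ell$-adic local systems}, arXiv:2006.03668.

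\bibitem{ST} T.~Schedler and A.~Tirelli, \emph{Symplectic resolutions for
multiplicative quiver varieties and character varieties for punctured
surfaces}, arXiv:1812.07687.

\bibitem{Seidenberg} A.~Seidenberg, \emph{Derivations and integral closure},
Pacific J. Math. \textbf{16} (1966), 167--173.

\bibitem{Shu} C.~Shu, \emph{Singularities of character varieties},
arXiv:2412.03436.

\bibitem{Springer} T.~A.~Springer, \emph{Linear algebraic groups}, 2nd ed.,
Birkh\"auser, 1998.

\bibitem{Su} T.~Su, \emph{Log Calabi--Yau compactifications of relative
character varieties}, arXiv:2611.39056.

\bibitem{Whang} J.~P.~Whang, \emph{Global geometry on moduli of local systems
for surfaces with boundary}, Compos. Math. \textbf{156} (2020), 1517--1559.

\end{thebibliography}
\end{document}
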